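\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter\let\c@equation\c@thm\makeatother
\numberwithin{equation}{section}
\def\bC{\mathbb{C}}\def\cD{\mathcal{D}}\def\cL{\mathcal{L}}\def\cO{\mathcal{O}}
\def\frg{\mathfrak{g}}\def\frt{\mathfrak{t}}
\def\Bun{{\rm Bun}}\def\Loc{{\rm Loc}}\def\Rep{{\rm Rep}}\def\Sk{{\rm Sk}}
\def\Hom{{\rm Hom}}\def\End{{\rm End}}\def\Diff{{\rm Diff}}\def\Hol{{\rm Hol}}
\def\ad{{\rm ad}\,}\def\pr{{\rm pr}}\def\st{{\rm st}}\def\Eu{{\rm Eu}}\def\KZ{{\rm KZ}}
\def\Dc{\cD^{\rm conv}}\def\De{\cD^{\rm exp}}\def\Dh{\cD^{\rm hol}}

\title{A quantum Riemann--Hilbert correspondence for character stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The stack of $G$-local systems on a compact Riemann surface of genus at least two has a Betti quantization, given by skein theory, and a de Rham quantization, given by twisted differential operators on $\Bun_G$. For $G$ simple and simply connected, we show that every skein defines a convergent differential operator of infinite order on $\Bun_G$. This identifies the $\hbar$-adically completed skein category with the category of all global operators of exponential type between tautological bundles. For $G=SL_2$, the convergent global operators form exactly the Kauffman bracket skein algebra, with no completion.
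\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec_intro}

A principal aim of the theory of shifted symplectic and Poisson structures \cite{PTVV,CPTVV} is the quantization of moduli stacks. For global quotients, Yeung \cite{Yeu21} expressed these structures in the Cartan model, partly in the hope of finding links with the quantizations that representation theory produces by explicit formulas. One of his motivating examples is the stack of local systems. On a Riemann surface this stack has two such quantizations, one built from quantum groups and the other from affine Lie algebras. In this paper we give an explicit isomorphism between them.

Let $C$ be a compact connected Riemann surface of genus $g\geq2$, and let $G$ be a simple, simply connected complex group. The Betti stack is the $0$-shifted symplectic global quotient
\[
\Loc_B=[\Rep/G],\qquad \Rep=\Hom(\pi_1(C),G).
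\]
It is quantized by the skein category $\Sk(C)$ \cite{BBJ18a,Coo23}. The de Rham stack $\Loc_{dR}$ of holomorphic connections is a twisted cotangent bundle of the stack $\Bun$ of holomorphic $G$-bundles. It is quantized by differential operators on $\cL^k$, where $\cL$ is the ample generator of the Picard group of $\Bun$, the level $k$ is complex, and
\[
\hbar=1/(k+h^\vee).
\]
The Riemann--Hilbert correspondence identifies $\Loc_B$ and $\Loc_{dR}$ as analytic stacks \cite{Sim94}, and we write $\Loc$ for either. It is not algebraic. The trace of a holonomy is a transcendental function of the connection, so it is not the symbol of any differential operator.

The abelian case suggests what to do. For the group $\bC^*$, a holonomy is the exponential of an affine function of the cotangent variable $p$, and its quantization is a translation $\exp(c\hbar\partial)$. We therefore allow operators of infinite order whose total symbols satisfy
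\begin{equation}\label{exp_bound}
|w(s,p,\hbar)|\leq Me^{R|p|}
\end{equation}
locally in $s\in\Bun$. We call an operator \emph{convergent} if \eqref{exp_bound} holds for all small complex $\hbar$. It then acts on local holomorphic sections, and shrinks their domains by $O(|\hbar|)$. We say that a formal series in $\hbar$ has \emph{exponential type} if each coefficient satisfies such a bound. For vector bundles $E,E'$ on $\Bun$, this gives spaces $\Dc(E,E')\subset\De(E,E')$ of global operators from $E\otimes\cL^k$ to $E'\otimes\cL^k$ (see Definition \ref{global_def}).

An object $X$ of $\Sk(C)$ is a finite set of framed points $x_i$ coloured by representations $V_i$. It determines a tautological bundle $E_X$ on $\Bun$, with fibre $\bigotimes_i P_{x_i}\times_GV_i$ at $P$. We take skeins with coefficients in the ring $\Lambda=\bC\{\hbar\}$ of convergent power series.

\begin{thm}[=Theorems \ref{functor_thm}, \ref{iso_thm}, \ref{sl2_thm}]\label{main_intro}
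The holonomy of the Knizhnik--Zamolodchikov--Bernard (KZB) connection defines $\Lambda$-linear maps
\[
W:\Sk(X,X')\longrightarrow\Dc(E_X,E_{X'}),
\]
compatible with composition, with the following properties.
\begin{enumerate}
\item The principal symbol of $W(\Gamma)$ is the classical holonomy function of the graph $\Gamma$.
\item $W$ induces an isomorphism from the $\hbar$-adic completion of $\Sk(X,X')$ onto $\De(E_X,E_{X'})$.
\item For $G=SL_2$, $W$ is an isomorphism from the Kauffman bracket skein algebra of $C$ over $\Lambda$, at $A=-e^{\pi i\hbar/2}$, onto $\Dc(\cO,\cO)$.
\end{enumerate}
\end{thm}

Thus the algebra $\De(\cO,\cO)$, which is defined by the complex geometry of $\Bun$ alone, depends only on the oriented surface, and the mapping class group acts on it. The theorem is a counterpart at large level of the theorem of Beilinson and Drinfeld \cite{BD} that computes the global differential operators at the critical level. The radius of convergence in $\hbar$ depends on the skein and on the open set of $\Bun$. We do not know whether the completion in (2) can be removed, as it is in (3), for other groups. The classical limit of (2) is a Paley--Wiener theorem, which recovers the Betti algebraic structure from the de Rham side.

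\begin{thm}[=Theorem \ref{PW_thm}]
A holomorphic function on $\Loc$ is regular on $\Loc_B$ if and only if it has exponential type along the fibres of $\Loc_{dR}\to\Bun$, locally uniformly over the stable bundles.
\end{thm}

The idea of defining loop operators by the monodromy of conformal blocks is due to Verlinde \cite{Ver88}. Gaiotto and Teschner \cite{GT24} use it, by methods of conformal field theory, to make skein algebras act on certain single-valued solutions of the KZB equations. The KZB connection at complex level, and its classical limit, are described in \cite{Ber88,Fel96,BF04}. In genus zero, the relation between KZ equations and classical monodromy appears in \cite{Res92,TX23}. Ben-Zvi, Brochier and Jordan \cite[\S1.4.5]{BBJ18a} expected factorization homology to compute KZB monodromy, and the existence of $W$ confirms a form of this. Recent work on the Betti side constructs and compares formal quantizations \cite{KKMP,FGK26} and studies their periods \cite{GS26}. A period can identify two formal quantizations abstractly. It gives no convergence, and does not say which analytic operators are skeins. To our knowledge, the convergence of $W$ and parts (2) and (3) are new.

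The proof has three steps, which also describe the contents of the paper.
\begin{enumerate}
\item Along a path, the KZB equation is a Cauchy--Kovalevskaya problem on $\Bun$, so its holonomy converges (Appendix \ref{app_est}). Over a disc in $C$ it is gauge equivalent to the KZ equation, compatibly with fusion. This gives the skein relations (Section \ref{sec_functor}).
\item Near every boundary point of Simpson's compactification of the de Rham moduli space, the monodromy grows exponentially. This gives the Paley--Wiener theorem (Section \ref{sec_classical}).
\item A global operator with zero principal symbol can be divided by $\hbar$, and induction gives (2). For $SL_2$, a sharp WKB estimate shows that only finitely many multicurves occur (Section \ref{sec_comparison}).
\end{enumerate}
Since $g\geq2$, the moment map equations cut out complete intersections (Lemma \ref{Y_lem}). We can therefore work with underived stacks, and the proofs do not use the Cartan model itself.

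\medskip
\textbf{Notations and conventions.}

We work in the complex analytic category. The word ``regular'' refers to the algebraic structure of $\Loc_B$. The invariant form on $\frg$ gives long roots square length $2$, and $\{e_a\}$ is an orthonormal basis. On $V_X=\bigotimes_iV_i$ we put $\Omega_{ij}=\sum_ae_a^{(i)}e_a^{(j)}$. A \emph{disc} in $C$ is an open set biholomorphic to the unit disc.

The Drinfeld category \cite{Dri90} has the finite-dimensional representations of $G$ as objects, and morphisms $\Hom_G\otimes\Lambda$. It is a ribbon category with the KZ associator, braiding $e^{\pi i\hbar\Omega_{12}}$ and twist $e^{\pi i\hbar\Omega_{11}}$. Over $\bC[[\hbar]]$ it is equivalent to the representation category of the quantum group. For $U\subset C$ open, morphisms in $\Sk(U)$ are $\Lambda$-linear combinations of coloured ribbon graphs in $U\times[0,1]$, modulo isotopy and the relations that hold in a ball. A framing of a point is a nonzero tangent vector. The following morphisms are called \emph{elementary}.
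\begin{enumerate}[(a)]
\item \emph{Braids}, that is, paths of framed configurations.
\item \emph{Coupons}, that is, a morphism of colours at one point, or the insertion or deletion of a trivially coloured point.
\item \emph{Fusions} and their inverses. In a fusion, $x_1=c(\epsilon)$ moves along a smooth arc onto $x_2=c(0)$, the two framings being $c'(\epsilon)$ and $c'(0)$. The resulting point has colour $V_1\otimes V_2$.
\end{enumerate}
We use two known facts.
\begin{enumerate}[(S1)]
\item If $U$ is a disjoint union of discs, the elementary morphisms generate $\Sk(U)$. Let $U$ be one disc, with coordinate $z$, and write the framings as $\nu_i\partial_z$. There is a $\Lambda$-linear functor $Z$ on $\Sk(U)$ with $Z(X)=V_X\otimes\Lambda$. It sends a coupon to itself and a braid to the holonomy of
\[
\nabla^{\KZ}=d-\hbar\omega,\qquad \omega=\sum_{i<j}\Omega_{ij}\,d\log(z_i-z_j)+\tfrac12\sum_i\Omega_{ii}\,d\log\nu_i .
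\]
It sends a fusion to the regularized holonomy
\begin{equation}\label{reg_hol}
\lim_{\epsilon\to0}\epsilon^{-\hbar\Omega_{12}}\,\Hol_\epsilon,
\end{equation}
where $\Hol_\epsilon$ is the transport from the initial configuration to the parameter $\epsilon$. This is the Reshetikhin--Turaev functor of the Drinfeld category, written as a Kontsevich integral \cite{Dri90,LM96}.
\item Parallel transport along edges and contraction at coupons give an isomorphism from $\Sk(X,X')/\hbar$ onto the regular sections of $\Hom(E_X,E_{X'})$ on $\Loc_B$ \cite{BBJ18a,BBJ18b,Coo23}.
\end{enumerate}

\section{Operators of exponential type on $\Bun_G$}\label{sec_operators}

Let $S\subset\bC^l$ be open, with coordinates $s$ and dual coordinates $p$, and put $|p|=\sum|p_i|$. A \emph{symbol} is a series $w=\sum_{j\geq0}\hbar^jw_j(s,p)$ of matrix-valued holomorphic functions on $S\times\bC^l$. Expanding in $p$ and replacing $p^\alpha$ by $(\hbar\partial)^\alpha$, placed on the right, embeds symbols in matrices over $\Diff(S)[[\hbar]]$. Composition becomes
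\[
w\star w'=\sum_\alpha\frac{\hbar^{|\alpha|}}{\alpha!}\,\partial_p^\alpha w\;\partial_s^\alpha w' .
\]

\begin{defn}
We write $\Dh$ for the class of all symbols. A symbol is in $\De$ if each $w_j$ satisfies \eqref{exp_bound} locally in $s$, with constants that may depend on $j$. It is in $\Dc$ if, locally in $s$, the series converges for $|\hbar|<\varepsilon$ and its sum satisfies \eqref{exp_bound} there.
\end{defn}

A change of trivialization of a line bundle $\cL$ by a function $u$ acts by conjugation with $u^k$, where $k=\hbar^{-1}-h^\vee$. At each order in $\hbar$, this conjugation, and likewise a change of coordinates, acts on symbols by a substitution affine in $p$ and a differential operator with coefficients polynomial in $p$. By the Cauchy estimates, these operations and $\star$ preserve $\Dh$ and $\De$. They preserve $\Dc$ by Lemma \ref{speed_lem}. Hence all three classes define sheaves of operators from $E\otimes\cL^k$ to $E'\otimes\cL^k$ on any complex manifold or orbifold. The \emph{principal symbol} $\sigma=w_0$ is a section of $\Hom(E,E')$ on the twisted cotangent bundle $T^\natural S$, a torsor under $T^*S$.

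Now let $D\subset C$ be finite. A \emph{chart framed at $D$} is a complex manifold $S$ with a family of $G$-bundles $P_s$, trivialized over $D$, such that $H^0(\ad P_s(-D))=0$ and the Kodaira--Spencer map $T_sS\to H^1(\ad P_s(-D))$ is an isomorphism. The map $\pr:S\to\Bun$ is smooth. Every bundle occurs in a chart, and $D$ may be chosen to avoid any given finite set.

The Lie algebra $\frg^D$ acts on $S$ by changing the trivializations. It acts on bundles pulled back from $\Bun$, and kills pulled back sections. The principal symbols of the operators $\hbar\xi$, for $\xi\in\frg^D$, form the moment map $\mu:T^\natural S\to(\frg^D)^*$. The stable bundles form a connected dense open orbifold $\Bun^\st$, covered by charts with $D=\emptyset$. The superscript $\st$ will always denote the part of a space lying over it.

\begin{defn}\label{global_def}
A \emph{global operator} of one of the three classes is an operator $Q$ of that class on $\Bun^\st$ which, locally on every chart $S$, has a \emph{lift} of the same class. A lift is an operator $\widetilde Q$ such that $\widetilde Q\circ\pr^*=\pr^*\circ Q$ over $S^\st$.
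\end{defn}

It suffices to find a lift in one chart at each bundle. Indeed, $S\times_{\Bun}S'$ is a manifold submersive over both $S$ and $S'$, so a lift on $S$ can be extended to it locally and then restricted along a local section over $S'$.

For a chart $S$, let $Y$ be the space of triples $(s,\lambda,\nabla)$, where $\lambda\in\bC$ and $\nabla$ is a holomorphic $\lambda$-connection on $P_s$. The fibre $Y_1$ is a smooth chart of $\Loc$, and $Y_0$ consists of Higgs fields.

\begin{lem}\label{Y_lem}
Put $N=\dim S+(g-1)\dim G$. Each $Y_\lambda$ is reduced of pure dimension $N$, and $Y_\lambda\setminus Y_\lambda^\st$ has smaller dimension. The space $Y$ has pure dimension $N+1$. The scheme $\Rep$ is reduced and irreducible.
\end{lem}

\begin{proof}
The $\lambda$-connections with at most simple poles along $D$ form an affine bundle over $S$ of rank $\dim S$. Inside it, $Y_\lambda$ is cut out by $|D|\dim G$ residue equations. So its components have dimension at least $N$, and those of $Y$ at least $N+1$.

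The fibre of $Y_\lambda$ over $s$ is empty or has dimension $(g-1)\dim G+h^0(\ad P_s)$. By \cite[Proposition 2.1.2]{BD}, the locus $h^0(\ad P_s)=n$ has codimension greater than $n$ for every $n>0$. Hence the part of $Y_\lambda$ over these loci has dimension less than $N$. Where $h^0(\ad P_s)=0$, the equations are independent and $Y_\lambda$ is an affine bundle. Thus $Y_\lambda$ is a generically smooth complete intersection, so it is reduced, and the dimension statements follow. Finally, $\Rep$ is a $G$-bundle over $\Loc$. It is therefore reduced, and contains the connected manifold $\Rep^\st$ as a dense open subset.
\end{proof}

\section{Functoriality of KZB holonomy}\label{sec_functor}

Fix a chart $S$ framed at $D$. Consider the space of tuples $(s,x_1,\dots,x_n,\tau_1,\dots,\tau_n)$, where the $x_i\in C\setminus D$ are distinct and $\tau_i$ trivializes $P_s$ on the formal disc at $x_i$. Choose a coordinate $z$ near the points and put $t_i=z-z(x_i)$.

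We use Kac--Moody uniformization in the following form \cite{BF04}, \cite[Chapter 18]{FB04}. Regluing the bundle at $x_i$ by $e_at_i^m$ gives first order operators $J^a_{m,i}$ on local sections of $\cL^k$. These define $n$ commuting smooth representations of the affine Lie algebra at level $k$, in which $\frg[[t_i]]$ acts by changing $\tau_i$. They are compatible with forgetting other marked points or the framing at $D$. The vector fields $\partial_i$, which move $x_i$ while keeping the bundle and its formal trivializations fixed, commute with each other and satisfy
\[
[\partial_i,J^a_{m,j}]=-\delta_{ij}\,m\,J^a_{m-1,i}.
\]

By the Sugawara relation, the operators
\[
\nabla_i=\partial_i-\hbar\sum_a\sum_{m\geq0}J^a_{-1-m,i}J^a_{m,i}
\]
commute with all the $J^a_{m,j}$ and with each other. A section of $E_X\otimes\cL^k$ is a $V_X$-valued section $F$ of $\cL^k$ such that $J^a_{0,i}F=-e_a^{(i)}F$ and $J^a_{m,i}F=0$ for $m>0$. The $\nabla_i$ preserve these conditions. On the space of framed configurations we obtain the flat \emph{KZB connection}
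\begin{equation}\label{KZB}
\nabla=\sum_i\Big(\partial_i+\hbar\sum_ae_a^{(i)}J^a_{-1,i}\Big)dz_i+\sum_i\Big(\nu_i\partial_{\nu_i}-\frac\hbar2\Omega_{ii}\Big)d\log\nu_i .
\end{equation}
It does not depend on the coordinate. Replacing $z$ by $f(z)$ adds $\frac12\Omega_{ii}(f''/f')\,dz_i$ to $\sum_ae_a^{(i)}J^a_{-1,i}\,dz_i$ and adds $(f''/f')\,dz_i$ to $d\log\nu_i$, and the two contributions cancel.

\begin{lem}\label{local_lem}
Let $U\subset C\setminus D$ be a disc with coordinate $z$. Fix trivializations of $\cL$ on $S$ and of $P$ on $U\times S$. Over $U$ we have $\nabla=\nabla^{\KZ}+B$, where
\begin{equation}\label{B_eq}
B=\hbar\sum_{i,a}e_a^{(i)}\Big(v_a(x_i)+k\,\alpha_a(x_i)+\sum_{j=1}^nr_a(x_i,x_j)^{(j)}\Big)dz_i .
\end{equation}
Here $v_a(x)$ is a vector field on $S$, $\alpha_a(x)$ is a function on $S$, and $r_a(x,y)$ is a $\frg$-valued function on $S$. They are holomorphic in $x,y\in U$, including on the diagonal, and do not depend on $n$ or on the colours.
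\end{lem}

\begin{proof}
Let $\tau_s$ be the given trivialization of $P_s$. Over the dual numbers, reglue $P_s$ at $x$ by $1+\epsilon e_a/(z-z(x))$. The new framed bundle is uniquely isomorphic to $P_{s+\epsilon v}$ for a unique $v=v_a(x)$. Away from $x$ it is identified with $P_s$, so $\tau_{s+\epsilon v}=\tau_s(1+\epsilon\eta)$ on $U\setminus x$, where
\[
\eta(y)=\frac{e_a}{z(y)-z(x)}+r_a(x,y)
\]
with $r_a$ holomorphic.

Take $x=x_i$. Regluing at all the $x_j$ by the expansions of $\eta$ is then tangent to the locus where every $\tau_j$ is induced by $\tau_s$. On that locus it acts on $\cL^k$ by a lift $v_a(x_i)+k\alpha_a(x_i)$ of $v_a(x_i)$. It differs from $J^a_{-1,i}$ by the regular parts of the expansions, and these act on $F$ by minus their values at the $x_j$. Substitute this in \eqref{KZB}. The polar part of $\eta$ contributes $-\hbar\sum_{j\neq i}\Omega_{ij}\,dz_i/(z_i-z_j)$, and the rest is \eqref{B_eq}.
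\end{proof}

Since $\hbar k\equiv1$ modulo $\hbar$, the principal symbol of $\nabla$ at $(s,p)\in T^\natural S$ is induced, on each factor of $E_X$, by the connection
\[
\theta(s,p)=d+\sum_ae_a\big(\langle p,v_a(x)\rangle+\alpha_a(x)\big)dz
\]
on $P_s|_{C\setminus D}$. This is the usual identification of $\Loc_{dR}$ with a twisted cotangent bundle.

\begin{lem}\label{theta_lem}
The map $\theta$ identifies $\mu^{-1}(0)$ with $Y_1$, as analytic spaces.
\end{lem}

\begin{proof}
Up to sign, the linear part of $\theta$ is the Serre duality $T_s^*S\cong H^0(\ad P_s\otimes K_C(D))$. This settles the case $D=\emptyset$. In general $\nabla$ commutes with $\pr^*$, so for stable $P_s$ the points of $\mu^{-1}(0)$ give connections that are holomorphic on $C$. Hence, over $S^\st$, the connection $\theta(s,p)$ has at most simple poles. Its residue is $\pm\mu(s,p)$, since both are affine in $p$, have the same linear part up to sign, and vanish on $\mu^{-1}(0)$. By continuity of Laurent coefficients the same holds over $S$. So $\theta$ identifies $T^\natural S$ with the connections having simple poles along $D$, and $\pm\mu$ with the residue.
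\end{proof}

We now define $W$ on the elementary morphisms in $C\setminus D$. A coupon acts by the induced map of bundles. A braid acts by the holonomy of $\nabla$. A fusion acts by the limit \eqref{reg_hol}, formed with $\nabla$.

These operators are convergent. For a braid, cut the path into pieces that lie over discs and apply Lemmas \ref{local_lem} and \ref{dyson_lem}. Along a fusion the transport equation is $dF/d\epsilon=(\hbar\Omega_{12}/\epsilon+b(\epsilon))F$, where $b$ has bounded coefficients. So $\epsilon^{-\hbar\Omega_{12}}F$ satisfies an equation whose coefficients are $O(\epsilon^{-1/2})$ for small $\hbar$. By Lemma \ref{dyson_lem} the limit exists, and it and its inverse are convergent. A change of trivialization of $P$ commutes with $\Omega_{12}$ up to $O(\epsilon)$, so the limit is intrinsic.

The relations among these operators are controlled by the next lemma.

\begin{lem}\label{gauge_lem}
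Let $D=\emptyset$, let $S$ be a small polydisc, and let $U\subset C$ be a disc. For each list of colours there is an invertible element $\Psi$ of $\End(V_X)\otimes\Diff(S)[[\hbar]]$, holomorphic on all of $U^n$, such that $\nabla\circ\Psi=\Psi\circ\nabla^{\KZ}$. It is natural in the colours and under permutations, and is unchanged by adding a trivial colour. Its restriction to $z_1=z_2$ is the element attached to the colours $V_1\otimes V_2,V_3,\dots,V_n$.
\end{lem}

\begin{proof}
Identify $U$ with the unit disc, and trivialize $P$ on $U\times S$ by frames that are flat for $\theta(s,0)$. Then $\alpha_a=0$, so $B$ is divisible by $\hbar$ in $\Diff(S)[[\hbar]]$. Put $\Eu=\sum z_i\partial_{z_i}$ and $\Omega=\sum_{i<j}\Omega_{ij}$. The problem
\begin{equation}\label{radial}
\Eu\,\Psi=\hbar[\Omega,\Psi]-(\iota_{\Eu}B)\Psi,\qquad\Psi(0)=1,
\end{equation}
has a unique holomorphic solution. It is found order by order in $\hbar$, because $\Eu$ is invertible on holomorphic functions on $U^n$ that vanish at $0$.

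Uniqueness gives the naturality and the statement on trivial colours. By \eqref{B_eq}, the restriction of $B$ to $z_1=z_2$ is the form $B$ of the fused colours. By naturality, the solution for the fused colours commutes with the $G$-endomorphism $\Omega_{12}$ of $V_1\otimes V_2$. It therefore solves the restriction of \eqref{radial}, which proves the last statement.

It remains to show that $\Theta=d\Psi-\hbar[\omega,\Psi]+B\Psi$ vanishes. It has no $d\nu_i$ terms, since $\Psi$ commutes with $\Omega_{ii}$, and $\iota_{\Eu}\Theta=0$ by \eqref{radial}. Both connections are flat, so $\Theta$ is closed for the induced connection on endomorphisms. Contracting with $\Eu$ gives
\[
L_{\Eu}\Theta=\hbar[\Omega,\Theta]-(\iota_{\Eu}B)\Theta .
\]
So the lowest nonzero $\hbar$-coefficient of $\Theta$, if there is one, is invariant under dilations. But it is a sum of a holomorphic $1$-form and terms $f\,d\log(z_i-z_j)$ with $f(0)=0$, and such a form tends to zero under dilation towards the origin. Hence $\Theta=0$.
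\end{proof}

\begin{thm}\label{functor_thm}
The assignment $W$ extends uniquely to a $\Lambda$-linear functor on $\Sk(C)$ with values in convergent global operators. The principal symbol of $W(\Gamma)$ is the section attached to $\Gamma$ in {\rm(S2)}. If $D$ avoids $X$ and $X'$, then $W(\Gamma)$ has a lift on the whole of any chart framed at $D$.
\end{thm}

\begin{proof}
First let $D=\emptyset$ and let $S$ be small. For a disc $U$, put $W_U=\Psi Z\Psi^{-1}$, a functor on $\Sk(U)$. By Lemma \ref{gauge_lem} it agrees with $W$ on braids and coupons. It also agrees on fusions, because $\epsilon^{-\hbar\Omega_{12}}\Psi\,\epsilon^{\hbar\Omega_{12}}$ tends coefficientwise to $\Psi|_{z_1=z_2}$. So by (S1), $W_U$ and $W_{U'}$ agree on $\Sk(U'')$ whenever $U''\subset U\cap U'$ is a disjoint union of discs.

Let $\Gamma$ be a ribbon graph in general position. Regarding coupons as vertices, it meets each level $C\times\{t\}$ in a finite set. Every finite subset of $C$ lies in a disc. So $\Gamma$ can be cut at regular levels into layers, each lying over a disc $U$. Let $W(\Gamma)$ be the product of the values of the functors $W_U$ on the layers. A layer over both $U$ and $U'$ can be cut into thinner layers over disjoint unions of discs in $U\cap U'$. Hence $W(\Gamma)$ does not depend on the cuts or on the discs.

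Two isotopic graphs in general position are joined by an isotopy that keeps all levels finite. On a short interval of the isotopy, a single choice of cuts and discs works. Each layer changes by composition with the small braids traced by its end points, and these cancel in the product. So $W(\Gamma)$ is an isotopy invariant. A skein relation can be shrunk into one layer, and there it holds because $W_U$ is defined on $\Sk(U)$.

Thus $W$ is a functor. Its values are $\Lambda$-linear combinations of products of elementary operators. They are therefore convergent and intrinsically defined on $\Bun^\st$. The principal symbol is multiplicative, and on braids and fusions it is the parallel transport of $\theta$. This identifies $\sigma(W(\Gamma))$.

Finally, let $D$ avoid $X$ and $X'$. Move $\Gamma$ off $D\times[0,1]$, and express it through elementary morphisms in $C\setminus D$. The same expression defines a convergent operator on any chart framed at $D$. It lifts $W(\Gamma)$, because $\nabla$ commutes with $\pr^*$.
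\end{proof}

\section{Comparison of the classical limits}\label{sec_classical}

Fix a faithful representation of $G$ and finitely many generators $\gamma$ of $\pi_1(C)$. For $\rho\in\Rep$, let $\|\rho\|\geq1$ be the largest norm of the matrices $\rho(\gamma)^{\pm1}$. We compare $\log\|\rho\|$ with the size of the corresponding connection. The required compactness is a theorem of Simpson.

\begin{lem}\label{simpson_lem}
Let $\rho_n\in\Rep$ be irreducible. After passing to a subsequence, there are a chart and points $(s_n,\lambda_n,\nabla_n)\in Y$, with $\lambda_n\neq0$, such that $\rho_n$ is a monodromy representation of $\nabla_n/\lambda_n$, and which converge to a point of $Y$ that is not a nilpotent Higgs field.
\end{lem}

\begin{proof}
Let $M_{\rm Hod}$ be the moduli space of semistable $G$-bundles with $\lambda$-connection. It is a good quotient by $G$ of the space of such objects with a frame at a base point. By \cite[\S\S10--11]{Sim97}, the complement of the nilpotent cone in $M_{\rm Hod}$ has a proper geometric quotient by $\bC^*$. A subsequence of the $\rho_n$ converges in this quotient. Along a good quotient by a reductive group, every convergent sequence has a subsequence with a convergent lift \cite{Nee85}. Apply this twice. Over an irreducible representation the fibres of both quotients are single orbits, so the lifts represent the $\rho_n$. Near its limit the framed family is induced from some $Y$.
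\end{proof}

We say that a holomorphic section of $\Hom(E_X,E_{X'})$ on $\Loc$ has \emph{exponential type} if it satisfies \eqref{exp_bound} locally over $\Bun^\st$. No growth condition is imposed over the other bundles. The next lemma supplies one.

\begin{lem}\label{upper_lem}
Let $f$ be a holomorphic function of exponential type on $\Loc$, and put $F(s,\lambda,\nabla)=f(P_s,\nabla/\lambda)$ on $Y\setminus Y_0$. Near every point $y\in Y_0$ there is a bound $\log|F|\leq{\rm const}/|\lambda|$.
\end{lem}

\begin{proof}
For $y\in Y_0^\st$ this is the hypothesis. In general, choose $u:(Y,y)\to(\bC^N,0)$ which is finite on $Y_0$, and take a proper representative of the finite map $(\lambda,u)$. By Lemma \ref{Y_lem}, the image of $Y_0\setminus Y_0^\st$ has dimension less than $N$. After a linear change of $u$, it misses a compact set
\[
K=\{|u_1|=\delta,\ |u_2|,\dots,|u_N|\leq\delta'\}.
\]
So the bound holds uniformly for $u\in K$ and small $\lambda$. Since $Y$ has pure dimension $N+1$, the fibres of $(\lambda,u_2,\dots,u_N)$ are curves, finite over the $u_1$-disc. The maximum principle on these curves extends the bound to $|u_1|\leq\delta$.
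\end{proof}

The proof of the lower bound is a scalar version of the harmonic map to a building that Katzarkov, Noll, Pandit and Simpson attach to a WKB problem \cite{KNPS}. It needs no assumption on the spectral curve.

\begin{lem}\label{lower_lem}
Let $(s_n,\lambda_n,\nabla_n)\to(s,0,\varphi)$ in $Y$, with $\lambda_n\neq0$ and $\varphi$ not nilpotent. Let $\rho_n$ be any monodromy representation of $\nabla_n/\lambda_n$. Then $\liminf|\lambda_n|\log\|\rho_n\|>0$.
\end{lem}

\begin{proof}
Choose $x_0\in C$ where $\varphi$ is not nilpotent, and trivialize the bundles near $x_0$, holomorphically in $s$. Let $h\neq0$ in a Cartan subalgebra $\frt$ be conjugate to the semisimple part of $\varphi(x_0)$. Choose a dominant weight $\chi$ that vanishes on no Weyl conjugate of $h$. Let $V$ be the irreducible representation of highest weight $\chi$, and let $\mathcal C\subset V$ be the orbit of a highest weight vector. It is a cone with compact projectivization.

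The element $\varphi(x_0)$ kills no vector of $\mathcal C$. Otherwise a conjugate of it would lie in the parabolic subalgebra stabilizing the highest weight line, and in the kernel of the character $\chi$ of that subalgebra. Conjugating its semisimple part into $\frt$ within the parabolic would contradict the choice of $\chi$. By compactness, there are $c>0$ and a disc $\Delta$ around $x_0$ such that, for large $n$, every flat section $\psi$ with values in $\mathcal C$ satisfies
\begin{equation}\label{expanding}
|\psi'|\geq c\,|\psi|/|\lambda_n|\quad\text{on }\Delta .
\end{equation}

Put Hermitian metrics on the bundles $P_s\times_GV$, smoothly in $s$. On the universal cover of $C$, a flat frame with monodromy $\rho_n$ assigns a flat section $\psi_{n,v}$ to each $v\in V$. Set
\[
u_n(x)=|\lambda_n|\,\log\max_{v\in\mathcal C,\ |v|=1}|\psi_{n,v}(x)| .
\]
These functions are uniformly Lipschitz, because the $\nabla_n$ are bounded. Their Laplacians are bounded below by $-O(|\lambda_n|)$, because the sections are holomorphic and the metrics have bounded curvature. For each $\gamma\in\pi_1(C)$ we also have
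\[
|u_n(\gamma x)-u_n(x)|=O\big(|\lambda_n|(1+\log\|\rho_n\|)\big).
\]
Suppose $|\lambda_n|\log\|\rho_n\|\to0$ along a subsequence. Then a further subsequence of $u_n-u_n(x_0)$ converges locally uniformly to a subharmonic function that descends to $C$. As $C$ is compact, this function is zero.

On the other hand, \eqref{expanding} and the Cauchy estimate show that $|\psi|$ doubles somewhere on the circle of radius $2|\lambda_n|/c$ about any given point, as long as the circle lies in $\Delta$. Start at $x_0$ with the section that attains the maximum there, and repeat this a number of times proportional to $1/|\lambda_n|$. We get $\sup_\Delta u_n\geq u_n(x_0)+c'$ for large $n$, with $c'>0$ fixed. This is a contradiction.
\end{proof}

\begin{thm}\label{PW_thm}
A holomorphic section $f$ of $\Hom(E_X,E_{X'})$ on $\Loc$ is regular on $\Loc_B$ if and only if it has exponential type.
\end{thm}

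\begin{proof}
Regular sections have exponential type by (S2) and Theorem \ref{functor_thm}. For the converse, first let $f$ be a function. We claim that it has polynomial growth on $\Rep$. If not, there are $\rho_n$ with
\[
\frac{\log|f(\rho_n)|}{1+\log\|\rho_n\|}\longrightarrow\infty .
\]
By Lemma \ref{Y_lem} the irreducible representations are dense, so we may take the $\rho_n$ irreducible and apply Lemma \ref{simpson_lem}. Since $f(\rho_n)\to\infty$, we must have $\lambda_n\to0$. Lemmas \ref{upper_lem} and \ref{lower_lem} then give $\log|f(\rho_n)|\leq{\rm const}/|\lambda_n|\leq{\rm const}\cdot\log\|\rho_n\|$, a contradiction.

By Riemann extension and GAGA on a smooth compactification of a resolution of $\Rep$, the function $f$ is rational. A rational function that is holomorphic is regular, because the analytic local rings are faithfully flat over the algebraic ones.

In general, $f$ is an equivariant holomorphic map from $\Rep$ to $\Hom(V_X,V_{X'})^{Z(G)}$. For each regular section $f'$ of $\Hom(E_{X'},E_X)$, the function ${\rm tr}(f'f)$ has exponential type, and so is regular. A representation with Zariski dense image has closed orbit and stabilizer $Z(G)$. As $G$ is reductive, the values of the $f'$ at such a point span $\Hom(V_{X'},V_X)^{Z(G)}$. By Cramer's rule $f$ is rational, and therefore regular.
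\end{proof}

\section{Comparison of the quantizations}\label{sec_comparison}

\begin{lem}\label{division_lem}
Let $Q$ be a global operator of class $\Dh$. Then $\sigma(Q)$ extends to a holomorphic section on $\Loc$. If $\sigma(Q)=0$, then $Q/\hbar$ is a global operator of class $\Dh$.
\end{lem}

\begin{proof}
Let $\widetilde Q$ be a lift on a polydisc $S$ in a chart. The restriction of $\sigma(\widetilde Q)$ to $\mu^{-1}(0)=Y_1$ extends the pullback of $\sigma(Q)$ from $Y_1^\st$. By Lemma \ref{Y_lem} such an extension is unique, so these extensions glue and descend to $\Loc$.

Suppose $\sigma(Q)=0$. Since $\mu^{-1}(0)$ is reduced and $T^\natural S$ is Stein, we can write $\sigma(\widetilde Q)=\sum_\xi a_\xi\mu_\xi$ with $a_\xi$ holomorphic, where $\xi$ runs through a basis of $\frg^D$. The operator $\widetilde Q-\sum_\xi a_\xi\star(\hbar\xi)$ is divisible by $\hbar$. It still lifts $Q$, because $\xi\circ\pr^*=0$.
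\end{proof}

\begin{thm}\label{iso_thm}
The functor $W$ induces isomorphisms $\widehat{\Sk}(X,X')\cong\De(E_X,E_{X'})$, where $\widehat{\Sk}$ denotes the $\hbar$-adic completion.
\end{thm}

\begin{proof}
For skeins $\Gamma_n$, the series $\sum\hbar^nW(\Gamma_n)$ has exponential type. By the last statement of Theorem \ref{functor_thm}, its terms have lifts on common charts, so it is a global operator of class $\De$. This defines the map. By (S2), an element of the kernel is divisible by $\hbar$. The quotient is again in the kernel, because the target has no $\hbar$-torsion. As $\widehat{\Sk}$ is separated, the kernel is zero.

For surjectivity, let $\mathcal Q$ be the space of global operators of class $\Dh$ that have exponential type on $\Bun^\st$. It contains $\De(E_X,E_{X'})$. Let $Q\in\mathcal Q$. By Lemma \ref{division_lem} and Theorem \ref{PW_thm}, $\sigma(Q)$ is regular. By (S2) it equals $\sigma(W(\Gamma_0))$ for some skein $\Gamma_0$. By Lemma \ref{division_lem} again, $(Q-W(\Gamma_0))/\hbar$ lies in $\mathcal Q$. Induction gives $Q=\sum\hbar^nW(\Gamma_n)$.
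\end{proof}

From now on $G=SL_2$. Then $\Sk(\emptyset,\emptyset)$ is the Kauffman bracket skein algebra at $A=-e^{\pi i\hbar/2}$. It is free over $\Lambda$ on the \emph{multicurves}, the isotopy classes of disjoint unions of essential simple closed curves \cite{Prz99}. We must show that a convergent operator involves only finitely many of them. For this we measure growth along two well-chosen rays.

For a quadratic differential $q$ and a multicurve $\Gamma$, let $i_q(\Gamma)$ be the infimum of $\int|{\rm Re}\sqrt q|$ over the isotopy class. This is the intersection number with the vertical foliation of $q$. Call $q$ \emph{good} if it has simple zeros, has no vertical saddle connection, and $i_q$ is injective on multicurves. The first two conditions hold on a residual set. So does the third. Indeed, two distinct multicurves have equal intersection numbers only on a closed null set of measured foliations \cite{MS21}, and $q$ corresponds homeomorphically to its vertical foliation \cite{HM79}. Hence there is a $q$ such that both $q$ and $-q$ are good.

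Fix a stable bundle $P_{s_0}$ with no nonzero nilpotent Higgs field \cite{Lau88}. The map $\varphi\mapsto\frac12{\rm tr}\,\varphi^2$ from $T^*_{s_0}\Bun$ to $H^0(K_C^2)$ is homogeneous, vanishes only at $0$, and has source and target of equal dimension. It is therefore surjective.

Say that a symbol $w$ near $s_0$ has \emph{rate at most $a$ along $\varphi$} if, for each $j$ and each $\delta>0$, we have $w_j(s,tp)=O(e^{(a+\delta)t})$ as $t\to+\infty$, uniformly on some neighbourhood of $(s_0,\varphi)$. By the Cauchy estimates, such bounds add under $\star$, and a convergent symbol has finite rate.

\begin{lem}\label{wkb_lem}
Suppose that $q=\frac12{\rm tr}\,\varphi^2$ is good, and let $\Gamma$ be a multicurve. Then $W(\Gamma)$ has rate at most $i_q(\Gamma)$ along $\varphi$, and
\[
\lim_{t\to+\infty}t^{-1}\log|\sigma(W(\Gamma))(s_0,t\varphi)|=i_q(\Gamma).
\]
\end{lem}

\begin{proof}
The operator $W(\Gamma)$ is multiplicative over components and $i_q$ is additive. So we may assume that $\Gamma$ is a single curve.

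Consider a braid in which one point, coloured by $\bC^2$, moves along a path $c$ while the others stay fixed. By Lemma \ref{local_lem}, the coefficients of its holonomy satisfy equations
\[
\dot w_j=b\,w_j+(\text{terms linear in }w_{j-1}\text{ and }\partial_sw_{j-1},\text{ with bounded coefficients}),
\]
where $b$ is affine in $p$ and $b(s_0,t\varphi)=\pm t\varphi(\dot c)+O(1)$. Given $\delta>0$, cut $c$ into finitely many pieces. On each piece, arrange that a constant change of basis brings $\varphi(\dot c)$ within $\delta$ of a diagonal matrix. For $(s,p)$ near $(s_0,\varphi)$, the propagator of $b(s,tp)$ along any subpath then has norm at most
\[
{\rm const}\cdot\exp\Big(t\int\big(|{\rm Re}\sqrt q(\dot c)|+O(\delta)\big)\Big).
\]
Variation of constants and the Cauchy estimates give the same bound for each $w_j$, by induction on $j$. So the braid has rate at most $\int_c|{\rm Re}\sqrt q|$.

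Now take any representative of $\Gamma$. Up to a unit of $\Lambda$, its skein is obtained by creating two points, moving one of them around the curve, and annihilating them. We may use fusions along arcs of length $\delta$, and a path that follows the curve except for pieces of length $O(\delta)$. By Lemma \ref{dyson_lem} such fusions and their inverses have rate $O(\sqrt\delta)$. Let $\delta\to0$ and take the infimum over representatives. This proves the first statement.

For the second, $\Gamma$ is homotopic to a closed curve $c$ that avoids the zeros of $q$ and is transverse to the vertical foliation. To see this, take the geodesic in the flat metric $|q|$. It has no vertical segment. At a zero it makes an angle at least $\pi$ on each side, so each side contains at least one of the three vertical prongs. Push it to the side that contains exactly one.

A transverse closed curve realizes the intersection number \cite[Expos\'e 5]{FLP}. Along $c$, the eigenvalues $\pm\sqrt q(\dot c)$ of $\varphi(\dot c)$ have nonzero real part. For the branch with positive real part, the classical WKB asymptotics show that the trace of the holonomy is $(a_0+o(1))\exp(t\int_c\sqrt q)$, with $a_0\neq0$. This trace is $\pm\sigma(W(\Gamma))$.
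\end{proof}

\begin{thm}\label{sl2_thm}
For $G=SL_2$, the map $W:\Sk(\emptyset,\emptyset)\to\Dc(\cO,\cO)$ is an isomorphism of $\Lambda$-algebras.
\end{thm}

\begin{proof}
A free module embeds in its completion, so $W$ is injective by Theorem \ref{iso_thm}. Let $Q\in\Dc(\cO,\cO)$. By the same theorem, $Q=\sum\hbar^nW(L_n)$, where each $L_n$ is a finite complex linear combination of multicurves. Choose $\varphi$ such that $q$ and $-q$ are good. Choose $a$ such that $Q$ has rate at most $a$ along both $\varphi$ and $i\varphi$.

We claim that every multicurve $\Gamma$ occurring in some $L_n$ satisfies $i_q(\Gamma)\leq a$. Suppose this holds for $L_0,\dots,L_{n-1}$. By Lemma \ref{wkb_lem}, the operator $Q-\sum_{j<n}\hbar^jW(L_j)$ has rate at most $a$. Hence so does its leading coefficient $\sigma(W(L_n))$. Distinct multicurves grow at distinct rates along the ray $t\varphi$, so they cannot cancel. The growth rate of $\sigma(W(L_n))$ is therefore the largest $i_q(\Gamma)$ that occurs in $L_n$. This proves the claim. In the same way $i_{-q}(\Gamma)\leq a$.

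The sum $i_q+i_{-q}$ bounds the length in the flat metric, so only finitely many multicurves occur. Thus $Q=\sum c_\Gamma W(\Gamma)$ is a finite sum with $c_\Gamma\in\bC[[\hbar]]$. The principal symbols of these $W(\Gamma)$ are linearly independent. Evaluating total symbols at suitable points $(s,p)$ gives a square linear system for the $c_\Gamma$, with coefficients in $\Lambda$, which is invertible at $\hbar=0$. Hence $c_\Gamma\in\Lambda$.
\end{proof}

\appendix

\section{Convergent operators and their holonomy}\label{app_est}

We work locally on $\bC^l$, and write $\Delta(s,r)$ for the closed polydisc of radius $r$ about $s$.

\begin{lem}\label{speed_lem}
For small $\hbar\neq0$, a convergent symbol defines operators $Q$ on local holomorphic functions that satisfy, for some $M$ and $R$,
\begin{equation}\label{speed}
|Qf(s)|\leq M\sup_{\Delta(s,R|\hbar|)}|f| .
\end{equation}
Conversely, a family of linear operators on local holomorphic functions that is holomorphic in $\hbar\neq0$ and satisfies \eqref{speed} has a convergent symbol, bounded by $Me^{R|p|}$. Convergent operators are preserved by composition, by changes of coordinates, and by conjugation with $u^k$.
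\end{lem}

\begin{proof}
Write $w=\sum w_\alpha(s,\hbar)p^\alpha$. The bound \eqref{exp_bound} gives $|w_\alpha|\leq M(eR)^{|\alpha|}/\alpha!$. By the Cauchy estimates on $\Delta(s,2eR|\hbar|)$, the series $\sum w_\alpha(\hbar\partial)^\alpha f(s)$ converges and is at most $2^lM\sup|f|$.

Conversely, put $w(s,p,\hbar)=e^{-ps/\hbar}Q(e^{ps/\hbar})$. By \eqref{speed} it is bounded by $Me^{R|p|}$, so it extends holomorphically to $\hbar=0$. Its operator is $Q$, because exponentials span a dense subspace of the holomorphic functions on a polydisc.

Estimates of the form \eqref{speed} are preserved by composition and by changes of coordinates. They are preserved by conjugation with $u^k$ because $k(\log u(s')-\log u(s))$ is bounded for $s'\in\Delta(s,R|\hbar|)$.
\end{proof}

The next proof is Ovsyannikov's argument for the Cauchy--Kovalevskaya theorem \cite{Ovs65}, carried out at the scale $|\hbar|$.

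\begin{lem}\label{dyson_lem}
Let $b(t)=b_0+\sum_{i=1}^lb_i\,\hbar\partial_i$, for $t$ in an interval. Suppose that the matrices $b_i(t,s,\hbar)$ are continuous in $t$, holomorphic in $(s,\hbar)$, and of norm at most $\beta(t)$, where $0<I=\int\beta<\infty$. Then the holonomy of $dF/dt=b(t)F$ along the interval, and its inverse, satisfy \eqref{speed} with $R=3lI$.
\end{lem}

\begin{proof}
The holonomy is $\sum_n\int_{t_1<\dots<t_n}b(t_n)\cdots b(t_1)$. By the Cauchy estimate,
\[
\sup_{\Delta(s,r)}|b(t)f|\leq\beta(t)\,(1+l|\hbar|/\delta)\sup_{\Delta(s,r+\delta)}|f| .
\]
Apply this $n$ times with $\delta=R|\hbar|/n$. The $n$-th term then satisfies \eqref{speed} with constant
\[
\frac{I^n}{n!}\Big(1+\frac{ln}{R}\Big)^n\leq\Big(\frac{eI}n+\frac e3\Big)^n,
\]
and these constants are summable. The inverse is the holonomy along the reversed interval.
\end{proof}

\begin{thebibliography}{BBJ18b}
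\bibitem[BD]{BD} A. Beilinson, V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.
\bibitem[BBJ18a]{BBJ18a} D. Ben-Zvi, A. Brochier, D. Jordan, \emph{Integrating quantum groups over surfaces}, J. Topol. 11 (2018).
\bibitem[BBJ18b]{BBJ18b} D. Ben-Zvi, A. Brochier, D. Jordan, \emph{Quantum character varieties and braided module categories}, Selecta Math. 24 (2018).
\bibitem[BF04]{BF04} D. Ben-Zvi, E. Frenkel, \emph{Geometric realization of the Segal--Sugawara construction}, in Topology, geometry and quantum field theory, Cambridge, 2004.
\bibitem[Ber88]{Ber88} D. Bernard, \emph{On the Wess--Zumino--Witten models on Riemann surfaces}, Nuclear Phys. B 309 (1988).
\bibitem[CPTVV]{CPTVV} D. Calaque, T. Pantev, B. To\"en, M. Vaqui\'e, G. Vezzosi, \emph{Shifted Poisson structures and deformation quantization}, J. Topol. 10 (2017).
\bibitem[Coo23]{Coo23} J. Cooke, \emph{Excision of skein categories and factorisation homology}, Adv. Math. 414 (2023).
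\bibitem[Dri90]{Dri90} V. Drinfeld, \emph{Quasi-Hopf algebras}, Leningrad Math. J. 1 (1990).
\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach, V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).
\bibitem[Fel96]{Fel96} G. Felder, \emph{The KZB equations on Riemann surfaces}, arXiv:hep-th/9609153.
\bibitem[FGK26]{FGK26} J. Francis, O. Gwilliam, R. Kaipa, \emph{Quantization of Betti mapping stacks}, arXiv:2611.16137.
\bibitem[FB04]{FB04} E. Frenkel, D. Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., AMS, 2004.
\bibitem[GT24]{GT24} D. Gaiotto, J. Teschner, \emph{Quantum analytic Langlands correspondence}, arXiv:2402.00494.
\bibitem[GS26]{GS26} S. Gunningham, P. Safronov, \emph{Skein modules via perverse sheaves}, arXiv:2612.40928.
\bibitem[HM79]{HM79} J. Hubbard, H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).
\bibitem[KKMP]{KKMP} E. Karlsson, C. Keller, L. M\"uller, J. Pulmann, \emph{Deformation quantization via categorical factorization homology}, arXiv:2410.12516.
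\bibitem[KNPS]{KNPS} L. Katzarkov, A. Noll, P. Pandit, C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015).
\bibitem[Lau88]{Lau88} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988).
\bibitem[LM96]{LM96} T. Le, J. Murakami, \emph{The universal Vassiliev--Kontsevich invariant for framed oriented links}, Compositio Math. 102 (1996).
\bibitem[MS21]{MS21} J. March\'e, C.-L. Simon, \emph{Automorphisms of character varieties}, Ann. H. Lebesgue 4 (2021).
\bibitem[Nee85]{Nee85} A. Neeman, \emph{The topology of quotient varieties}, Ann. of Math. 122 (1985).
\bibitem[Ovs65]{Ovs65} L. Ovsyannikov, \emph{A singular operator in a scale of Banach spaces}, Soviet Math. Dokl. 6 (1965).
\bibitem[PTVV]{PTVV} T. Pantev, B. To\"en, M. Vaqui\'e, G. Vezzosi, \emph{Shifted symplectic structures}, Publ. Math. IH\'ES 117 (2013).
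\bibitem[Prz99]{Prz99} J. Przytycki, \emph{Fundamentals of Kauffman bracket skein modules}, Kobe J. Math. 16 (1999).
\bibitem[Res92]{Res92} N. Reshetikhin, \emph{The Knizhnik--Zamolodchikov system as a deformation of the isomonodromy problem}, Lett. Math. Phys. 26 (1992).
\bibitem[Sim94]{Sim94} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES 80 (1994).
\bibitem[Sim97]{Sim97} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).
\bibitem[TX23]{TX23} V. Toledano Laredo, X. Xu, \emph{Stokes phenomena, Poisson--Lie groups and quantum groups}, Adv. Math. 429 (2023).
\bibitem[Ver88]{Ver88} E. Verlinde, \emph{Fusion rules and modular transformations in 2D conformal field theory}, Nuclear Phys. B 300 (1988).
\bibitem[Yeu21]{Yeu21} W.-K. Yeung, \emph{Shifted symplectic and Poisson structures on global quotients}, arXiv preprint, March 2021.
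\end{thebibliography}

\end{document}
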